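\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Vv}{\mathbb{V}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Gg}{\mathbb{G}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\van}{\mathrm{van}}

\begin{document}

\title[Generic Torelli for hyperplane sections]{Generic Torelli theorems for hyperplane sections and their complements}
\author{Claude}
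\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least three with $p_g(X)>0$. We prove that, in every projective embedding of $X$, a very general hyperplane section is determined up to automorphisms of $X$ by the rational Hodge structure on its vanishing cohomology. The proof passes through a generic Torelli theorem for the mixed Hodge structure on the complement of the section. That theorem also applies to surfaces, and to log Calabi--Yau pairs in every dimension from four on.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Generic Torelli theorems for divisors have usually been proved by differentiating the period map. For hypersurfaces in projective space this was done in \cite{Do83,DG84,CG90,Vo22}. For other ambient varieties the basic result is Green's \cite{Gr85}: if $K_X$ is very ample and $L$ is sufficiently ample, the period map on $|L|$ has degree one modulo automorphisms of $X$. Aguilar, Green and Griffiths \cite{AGG24} extended the method to the mixed Hodge structure, or MHS, of a complement $X\setminus Y$. They obtained a generic Torelli theorem for a cubic threefold with an anticanonical K3 surface; see also \cite{Wa26,Ag26}.

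These arguments recover equations from a Jacobian ring, so they need either explicit equations or a high degree. For an arbitrary very ample $L$, even the statement that the divisors vary maximally in moduli is recent. It is part of a conjecture of Beauville \cite{Be25} on non-uniruled varieties, and Bricalli and Pirola \cite{BP26} proved it when $p_g(X)>0$ and $h^{n-1,0}(X)=0$, where $n=\dim X$.

Our first goal is a Torelli theorem with no positivity assumption on the embedding. We work over $\C$, and cohomology has rational coefficients. Isomorphisms of Hodge structures are not required to preserve polarizations.

\begin{thm}\label{thm:pg}
Let $X,X'\subset\Pp^N$ be smooth nondegenerate varieties of dimension $n\geq3$ with positive geometric genus. Let $Y$ be a very general hyperplane section of $X$, and let $Y'$ be any smooth hyperplane section of $X'$. If the Hodge structures $H^{n-1}_{\van}(Y)$ and $H^{n-1}_{\van}(Y')$ are isomorphic, then a projective transformation takes $(X,Y)$ to $(X',Y')$.
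\end{thm}

The second goal is to treat the MHS of pairs in the same generality, and to allow varieties without holomorphic $n$-forms. Suppose $H^n(X)\neq0$, and let $c$ be the least integer with $H^{n-c,c}(X)\neq 0$. We call $n-2c$ the \emph{level} of $X$. Let $T\subset H^n(X)$ be the smallest rational sub-Hodge structure whose complexification contains $H^{n-c,c}(X)$. Consider the following condition on $X\subset\Pp^N$.

\begin{itemize}
\item[$(*)$] For every nonzero linear form $s$ and every nonzero rational sub-Hodge structure $T_1\subset T$, the multiplication map
\[ s:\ T_1^{n-c,c}\longrightarrow H^c(X,\Omega_X^{n-c}(1)) \]
is nonzero.
\end{itemize}

If $p_g(X)>0$, then $c=0$ and $(*)$ holds in every embedding. If $c=1$ and $\Oo_X(1)=-K_X$, the multiplication is the map $H^0(-K_X)\otimes H^1(\Omega_X^{n-1})\to H^1(T_X)$ from which the symmetric form of \cite{AGG24} is built. Theorem \ref{thm:pg} is the case $c=0$ of part (ii) below.

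\begin{thm}\label{thm:main}
Let $X,X'\subset\Pp^N$ be smooth nondegenerate varieties of dimension $n$ and of the same level, both satisfying $(*)$. Let $Y$ be a very general hyperplane section of $X$, and let $Y'$ be any smooth hyperplane section of $X'$. Assume one of the following.
\begin{itemize}
\item[(i)] The level is at least $2$, and $H^n(X\setminus Y)\cong H^n(X'\setminus Y')$ as MHS.
\item[(ii)] The level is at least $3$, and $H^{n-1}_{\van}(Y)\cong H^{n-1}_{\van}(Y')$ as Hodge structures.
\end{itemize}
Then a projective transformation takes $(X,Y)$ to $(X',Y')$.
\end{thm}

Here the countably many proper subvarieties that $Y$ must avoid depend on $X$ and $X'$. Taking $X'=X$ gives the conclusion of Green's theorem.

\begin{cor}\label{cor:degree}
Let $X\subset \Pp^N$ satisfy $(*)$ and have level at least $3$; for instance, let $n\geq 3$ and $p_g(X)>0$. Then the period map of the smooth hyperplane sections, taken modulo projective automorphisms of $X$, has degree one onto its image.
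\end{cor}

The third goal is to let $X$ vary. For this an infinitesimal Torelli theorem for $X$ is enough.

\begin{cor}\label{cor:CY}
In each of the following classes, a pair $(X,Y)$ with $Y$ very general in its linear system is determined by the MHS on $H^n(X\setminus Y)$ among all smooth pairs of the class.
\begin{itemize}
\item[(a)] $X$ has dimension $n\geq2$, trivial canonical bundle and $H^1(\Oo_X)=0$, and $Y$ is very ample.
\item[(b)] $X\subset\Pp^{n+1}$ is a Fano hypersurface of degree $d$, with $n\geq4$ and $2d\geq n+4$, and $Y\in|-K_X|$. In this case $X$ is also taken very general.
\end{itemize}
\end{cor}

In (a), generic Torelli can fail for $X$ alone \cite{OR18,BCP20}.

The idea is to recover the linear structure of the space of hyperplanes. Over any curve of hyperplanes, the extension class of $H^n(X\setminus Y)$ has a self-intersection, and under $(*)$ this number computes the degree of the curve (section \ref{sec:MHS}). It follows that a correspondence preserving the MHS is finite, and the Hodge bundle then forces it to be linear. Biduality recovers $X$ (section \ref{sec:pairs}). Finally, a connectivity statement valid for every embedding shows that the pure variation already determines the relevant part of the mixed one (section \ref{sec:pure}).

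Several ingredients have earlier sources. The link between normal functions and restriction to singular hyperplane sections comes from \cite{GG07,BFNP09}. Pulling the family back to a curve and using its intersection form appears in \cite{Sc09}, and the local corrections that $(*)$ excludes are the height jumps of \cite{BP19}. The description of Hodge bundles by pole order across the discriminant follows \cite{Sc12}. Proposition \ref{prop:nori} is a variant of Nori's theorem \cite{No93}, in which high degree is traded for a restriction on Hodge types. Our results do not cover level at most one, which includes the cubic threefold, and for surfaces we prove only the mixed statement.

\section{Mixed Hodge structures of hyperplane sections}\label{sec:MHS}

\subsection{Definitions}
Let $X\subset\Pp^N$ be smooth and nondegenerate of dimension $n\geq 2$. Let $V$ be the space of linear forms and $P$ the space of hyperplanes. A point $y\in P$ has an equation $s_y\in V$ and gives a section $Y_y\subset X$. For a morphism $B\to P$, let $\Yy_B\subset X\times B$ be the induced family. Let $\Delta\subset P$ be the dual variety, which is irreducible, and put $U=P\setminus\Delta$. We write $(\alpha,\beta)$ for the intersection form on $H^n(X)$.

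Let $\Vv$ be the variation of Hodge structure on $U$ with fibers
\[ H^{n-1}_{\van}(Y_y)\cong H^{n-1}(Y_y)/H^{n-1}(X), \]
equipped with the intersection form. For $y\in U$ there is an exact sequence
\begin{equation}\label{eq:ext}
0\to\Vv_y\to H^n(X,Y_y)\to H^n_{\prim}(X)\to0 .
\end{equation}
Given a smooth variety $B^\circ$ with a map to $U$, we use the same symbol for $\Vv$ and its pullback. The connecting homomorphism of (\ref{eq:ext}) is a map
\[ \nu:H^n_{\prim}(X)\to H^1(B^\circ,\Vv). \]
Up to sign, $\nu(\alpha)$ is also the image of $\alpha|_{\Yy_{B^\circ}}$ under the Leray spectral sequence. Indeed, both classes are represented by the differences of local liftings of $\alpha$ to relative cohomology. The group $H^1(B^\circ,\Vv)$ carries a MHS of weights $\geq n$ that depends only on the variation $\Vv$, and the Leray spectral sequence is compatible with it \cite{Sa90,Ar05}. So $\nu$ is a morphism of MHS.

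For the rest of this section, $X$ satisfies $(*)$ and has level $n-2c\geq2$. By semisimplicity, every nonzero sub-Hodge structure of $T$ has a nonzero $(n-c,c)$ part. Conversely, every irreducible sub-Hodge structure of $H^n(X)$ with such a part lies in $T$.

\begin{lem}\label{lem:restrict}
The restriction $T\to H^n(Y_y)$ is zero for every $y\in P$.
\end{lem}
\begin{proof}
Let $i:D\to X$ be a resolution of the components of $(Y_y)_{\mathrm{red}}$, and let $I\subset H^n(X)$ be the image of the Gysin map. For $\beta\in H^{c-1}(D,\Omega_D^{n-c-1})$ and $\eta\in H^{n-c}(X,\Omega_X^c(-1))$, Serre duality gives
\[ \langle s_y\cdot i_*\beta,\eta\rangle=\langle\beta,i^*(s_y\eta)\rangle=0 . \]
Thus $s_y$ kills $I^{n-c,c}$. If this space were nonzero, $I$ would contain a nonzero sub-Hodge structure of $T$, contrary to $(*)$. So $I^{n-c,c}=0$, and by conjugation $I^{c,n-c}=0$. Hence $T$ is orthogonal to $I$, which means that $i^*T=0$. The restrictions from $H^n(X)$ to $H^n(Y_y)$ and to $H^n(D)$ have the same kernel \cite[8.2.7]{De74}.
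\end{proof}

In particular $T$ is primitive, so $H^n(X)=T\oplus T^\perp$ and $F^{n-c}T^\perp=0$. For $y\in P$ put
\[ \Hh_y=H^n(X\setminus Y_y)/\operatorname{im}(T^\perp),\qquad \Gg_y=\Hh_y^\vee\subset H_n(X\setminus Y_y)\cong H^n(X,Y_y). \]
Over $U$ these are admissible variations of MHS \cite{SZ85,Sa90}. We ignore the Tate twist in the duality. They sit in exact sequences
\[ 0\to T\to\Hh\to\Vv(-1)\to0,\qquad 0\to\Vv\to\Gg\to T\to0, \]
and the class of the second extension is $\nu|_T$.

\subsection{Degree of the extension class}
Let $B$ be a smooth projective curve and $u:B\to P$ a morphism. Let $j:B^\circ\to B$ be a nonempty open subset mapping to $U$. Then $H^1(B,j_*\Vv)$ is a subspace of $H^1(B^\circ,\Vv)$. The pairing $j_*\Vv\otimes j_*\Vv\to\Q$ gives it a bilinear form $\langle\ ,\ \rangle$, which depends only on the local system $\Vv$ and its form.

\begin{prop}\label{prop:height}
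We have $\nu(T)\subset H^1(B,j_*\Vv)$, and for $\alpha,\beta\in T$,
\[ \langle\nu(\alpha),\nu(\beta)\rangle=\pm\deg(u^*\Oo_P(1))\cdot(\alpha,\beta), \]
with a sign depending only on $n$.
\end{prop}
\begin{proof}
The family $f:\Yy_B\to B$ is an irreducible divisor in $X\times B$, of class $h+e\cdot[\mathrm{pt}]$, where $h=c_1(\Oo_X(1))$ and $e=\deg u^*\Oo_P(1)$. Therefore
\[ \int_{\Yy_B}\alpha\beta=e\,(\alpha,\beta). \]
By Lemma \ref{lem:restrict}, $\alpha$ vanishes on every fiber of $f$, including the singular ones. So it defines a class $[\alpha]\in H^1(B,R^{n-1}f_*\Q)$. The Leray spectral sequence is multiplicative. Hence the integral equals $\pm[\alpha]\cup[\beta]$, computed in $H^2(B,R^{2n-2}f_*\Q)=H^2(B,\Q)$.

This product can be computed after mapping $R^{n-1}f_*\Q$ to the orthogonal sum
\[ j_*j^*R^{n-1}f_*\Q=j_*\Vv\oplus H^{n-1}(X). \]
The component of $[\alpha]$ in $H^1(B,j_*\Vv)$ restricts to $\pm\nu(\alpha)$ on $B^\circ$. The other component lies in $H^1(B)\otimes H^{n-1}(X)$, where the form is nondegenerate by hard Lefschetz. Its product with $\theta\otimes\eta$ is
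\[ \pm\int_{X\times B}\alpha\,\theta\,\eta\,(h+e[\mathrm{pt}])=0 . \]
So this component vanishes, and the formula follows.
\end{proof}

\subsection{Monodromy}
\begin{lem}\label{lem:mon}
The variety $\Delta$ is a hypersurface, and a small loop around it does not act on $\Vv$ as a scalar. Moreover $\Vv$ has rank at least $2$, and every subgroup of finite index in $\pi_1(U)$ acts absolutely irreducibly on it.
\end{lem}
\begin{proof}
If $B$ is a finite cover of a general line, Proposition \ref{prop:height} shows that $\nu$ is injective on $T$. So $\Vv\neq0$. By Lefschetz theory \cite[Ch.~3]{Vo03}, $\Delta$ is then a hypersurface, the vanishing cycles are nonzero, and $\Vv$ is absolutely irreducible.

Suppose the monodromy is finite. Then the Hodge decomposition of $\Vv$ is flat, so by irreducibility $\Vv$ has a single Hodge type. Choose $B$ so that $\Vv$ is constant on $B^\circ$. Then $W_nH^1(B^\circ,\Vv)=H^1(B)\otimes\Vv$ has only types $(a,b)$ with $|a-b|\leq1$. It cannot contain $\nu(T)$, a contradiction.

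An infinite monodromy group of a Lefschetz pencil is Zariski dense in the symplectic or orthogonal group \cite[\S4.4]{De80}. In the orthogonal case the rank is at least $3$, since a polarization in even weight and rank at most $2$ is definite. So the identity component acts absolutely irreducibly. A small loop acts by a nontrivial transvection or a reflection, and neither is a scalar.
\end{proof}

\subsection{The Hodge bundle across the discriminant}
On $X\times P$, consider the complex of forms relative to $P$
\[ K=\big[\Omega_X^{n-c}(\Yy_P)\to\Omega_X^{n-c+1}(2\Yy_P)\to\cdots\to\Omega_X^n((c+1)\Yy_P)\big], \]
placed in degrees $n-c,\ldots,n$. Let $\Ee$ be its $n$-th direct image on $P$, and put $M=H^c(X,\Omega_X^{n-c}(1))$. The inclusion $\Omega_X^{\geq n-c}\subset K$ gives a map $H^{n-c,c}(X)\otimes\Oo_P\to\Ee$.

\begin{lem}\label{lem:E}
The sheaf $\Ee$ commutes with base change. There is a surjection $\Ee\to M\otimes\Oo_P(1)$ whose kernel has a finite filtration by quotients of direct sums of line bundles $\Oo_P(k)$ with $k\geq2$. The composite
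\[ H^{n-c,c}(X)\otimes\Oo_P\to\Ee\to M\otimes\Oo_P(1) \]
is given at $y$ by $\alpha\mapsto s_y\cdot\alpha$.
\end{lem}
\begin{proof}
The spectral sequence of the complex has
\[ E_1^{a,b}=H^b(X,\Omega_X^a(k))\otimes\Oo_P(k),\qquad k=a-n+c+1 . \]
By Akizuki--Nakano these terms vanish for $a+b>n$. Thus $\Ee$ is the top direct image, so it commutes with base change. Each $E_\infty^{a,n-a}$ is a quotient of $E_1^{a,n-a}$, with equality in the first column $a=n-c$. In that column the inclusion of $\Omega_X^{n-c}$ is multiplication by the equation of $\Yy_P$.
\end{proof}

Let $U^+\subset P$ be the set of sections that are smooth or have a single node. Its complement has codimension at least two. At a node the Hodge ideals $I_k$ are trivial for $k\leq n/2-1$ \cite[Theorem D]{MP19}, and so for $k\leq c$. Hence, for $y\in U^+$, the complex $K|_{X\times y}$ is the step $F^{n-c}$ of the Hodge filtration on the de Rham complex of $\Oo_X(*Y_y)$. By Saito's strictness theorem \cite{Sa90},
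\begin{equation}\label{eq:fiber}
\Ee\otimes\C(y)=F^{n-c}H^n(X\setminus Y_y,\C)\hookrightarrow\Hh_y\otimes\C .
\end{equation}
The last map is injective because $F^{n-c}T^\perp=0$ and morphisms of MHS are strict. In particular $\Ee|_U$ is the Hodge bundle $F^{n-c}\Hh$.

\begin{lem}\label{lem:node}
Let $y_0\in U^+$. In a small neighborhood of $y_0$ the following hold.
\begin{itemize}
\item[(a)] There are single-valued flat sections $\gamma_1,\ldots,\gamma_m$ of $\Gg$ whose periods define a split injection $\Ee\to\Oo^m$.
\item[(b)] If a flat section $\gamma$ of $\Gg$ is fixed by a positive power of the local monodromy $\mu$, then the period on $\gamma$ of every holomorphic section of $\Ee$ is bounded near $y_0$.
\end{itemize}
\end{lem}
\begin{proof}
A cycle in $X\setminus Y_{y_0}$ avoids all nearby sections, and integration over it is a holomorphic map $\Ee\to\Oo$. Take for the $\gamma_i$ a basis of $\Gg_{y_0}$. By (\ref{eq:fiber}) the map $\Ee\to\Oo^m$ is injective on the fiber at $y_0$, so it is split injective nearby. This proves (a).

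For (b) we may assume $y_0\in\Delta$. Let $Z$ be a closed regular neighborhood of $Y_{y_0}$ containing the nearby sections. For a nearby $y\in U$, it is homotopy equivalent to $Y_y$ with one $n$-cell attached. So
\[ H_n(X\setminus Y_y,X\setminus Z)\cong H^n(Z,Y_y)\cong\Q . \]
The cycles coming from $X\setminus Z$ therefore form a subspace of codimension at most one in $H_n(X\setminus Y_y)$. They are fixed by $\mu$, and $\mu\neq1$, so this subspace is $\ker(\mu-1)$. These cycles have holomorphic periods.

The operator $\mu-1$ has rank one. By the Picard--Lefschetz formula its image is spanned by the tube $\tau$ over the vanishing sphere. If $n$ is even, $\mu$ is unipotent, so $\gamma\in\ker(\mu-1)$ and we are done. If $n$ is odd, then $\mu\tau=-\tau$ and $H_n(X\setminus Y_y)=\ker(\mu-1)\oplus\Q\tau$.

It remains to bound the periods on $\tau$. Near the node, choose coordinates in which $\Yy_P$ is $\sum x_i^2=t$, where $t$ is a local equation of $\Delta$. On a Stein neighborhood of the node, a section of $\Ee$ is represented by a form $g\,dx/(\sum x_i^2-t)^{c+1}$ with $g$ holomorphic. The substitution $x=\sqrt t\,\xi$ shows that its period on $\tau$ is $O(|t|^{n/2-c-1})$. This is bounded because $n-2c\geq2$.
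\end{proof}

\section{Generic Torelli theorem for pairs}\label{sec:pairs}

In this section $X,X'\subset\Pp^N$ satisfy $(*)$ and have the same level $n-2c\geq2$. Objects attached to $X'$ carry a prime.

\subsection{Correspondences}
\begin{defn}
A \emph{correspondence} is a smooth irreducible variety $C^\circ$ with a quasi-finite morphism $(p,p'):C^\circ\to U\times U'$ such that $p$ is dominant.
\end{defn}

Let $C$ be the normalization of the closure of the image in $P\times P'$, taken in the function field of $C^\circ$. It is a normal projective variety, finite over $P\times P'$, and it contains $C^\circ$ as an open subset. Put $A=p^*\Oo_P(1)$ and $A'=p'^*\Oo_{P'}(1)$. Since $p$ is dominant, the image of $\pi_1(C^\circ)$ has finite index in $\pi_1(U)$. By Lemma \ref{lem:mon}, $\Vv$ is absolutely irreducible on $C^\circ$.

\begin{lem}\label{lem:finite}
Let $\phi_1:\Vv'\to\Vv$ be an isomorphism of local systems on $C^\circ$. Let $\phi_0:T'\to T$ be a linear map such that $\phi_1\nu'=\nu\phi_0$ as maps $T'\to H^1(C^\circ,\Vv)$. Then $\phi_0$ is injective, $A'\equiv\lambda A$ for some $\lambda>0$, and both $p:C\to P$ and $p':C\to P'$ are finite and surjective.
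\end{lem}
\begin{proof}
By Schur's lemma, $\phi_1$ multiplies the intersection form by a constant $\kappa\neq0$. Let $B$ be the normalization of a curve in $C$ that meets $C^\circ$. Applying Proposition \ref{prop:height} to $X$ and to $X'$ gives
\begin{equation}\label{eq:degrees}
\kappa\,(A'\cdot B)\,(\alpha,\beta)=(A\cdot B)\,(\phi_0\alpha,\phi_0\beta),\qquad\alpha,\beta\in T'.
\end{equation}
Choosing $(\alpha,\beta)\neq0$, we get $A'\cdot B=\lambda\,A\cdot B$ with $\lambda$ independent of $B$. The map $p'$ is not constant, since $\Vv'\cong\Vv$ is not a constant local system. So $\lambda>0$, and (\ref{eq:degrees}) shows that $\phi_0$ is injective.

The class $A'-\lambda A$ has degree zero on all general complete intersection curves. By the Hodge index theorem it is numerically trivial. As $A+A'$ is ample, $A$ and $A'$ are both ample, so $p$ and $p'$ are finite. Then $\dim C=N=\dim P'$, and $p'$ is surjective.
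\end{proof}

\subsection{Linearity}
\begin{prop}\label{prop:linear}
Let $C^\circ$ be a correspondence with an isomorphism $\phi:\Hh\to\Hh'$ of variations of MHS. Then $p'=\psi\circ p$, where $\psi:P\to P'$ is induced by a projective transformation taking $X$ to $X'$.
\end{prop}
\begin{proof}
The dual of $\phi$ is an isomorphism of extensions $\Gg'\to\Gg$, so Lemma \ref{lem:finite} applies. In particular the roles of $X$ and $X'$ are symmetric. On $C^\circ$, the map $\phi$ gives an isomorphism $p^*\Ee\to p'^*\Ee'$.

\smallskip
\emph{Step 1: this isomorphism extends in codimension one.}
Let $E$ be a prime divisor in $C\setminus C^\circ$, and let $x$ be a general point of $E$. Since $p$ and $p'$ are finite, $p(x)\in U^+$ and $p'(x)\in U'^+$. Choose $\gamma'_1,\ldots,\gamma'_m$ near $p'(x)$ as in Lemma \ref{lem:node}(a). The sections $\phi^\vee\gamma_i'$ of $\Gg$ are fixed by the monodromy around $E$. If $p(x)\in\Delta$, that monodromy is a positive power of $\mu$.

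Let $\sigma$ be a holomorphic section of $p^*\Ee$ near $x$. The functions
\[ \langle\phi\sigma,\gamma_i'\rangle=\langle\sigma,\phi^\vee\gamma_i'\rangle \]
are single-valued, and they are bounded by Lemma \ref{lem:node}(b). So they extend holomorphically across $E$. By Lemma \ref{lem:node}(a), so does $\phi\sigma$. The same argument applies to $\phi^{-1}$. Hence $p^*\Ee\cong p'^*\Ee'$ on an open set $C^+\subset C$ whose complement has codimension at least two.

\smallskip
\emph{Step 2: the correspondence is linear.}
Holomorphic sections of line bundles on $C^+$ extend to $C$, because $C$ is normal. Condition $(*)$ gives $M'\neq0$, so the composite
\[ p^*\Ee\to p'^*\Ee'\to M'\otimes A' \]
is nonzero. By Lemma \ref{lem:E}, there is a nonzero map $A^k\to A'$ for some $k\geq1$. Thus $\lambda\geq1$, and by symmetry $\lambda=1$.

It follows that $\Hom(A^k,A')=\Hom(A'^k,A)=0$ for $k\geq2$. So $\phi$ and $\phi^{-1}$ descend to inverse isomorphisms between $M\otimes A$ and $M'\otimes A'$. In particular the numerically trivial bundle $A'\otimes A^{-1}$ has a nonzero section, and is trivial. After fixing $A\cong A'$, our isomorphism is a constant linear map $g:M\to M'$.

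On $W_n\Hh=T$, the map $\phi$ is a constant isomorphism of Hodge structures $T\to T'$. The last assertion of Lemma \ref{lem:E} now says that, for $x\in C^\circ$ and a suitable scaling of the equations,
\[ g(s_{p(x)}\cdot\alpha)=s'_{p'(x)}\cdot\phi(\alpha)\qquad\text{for all }\alpha\in H^{n-c,c}(X). \]
By $(*)$, multiplication embeds $V$ in $\Hom(H^{n-c,c}(X),M)$, and likewise for $V'$. The fixed linear isomorphism $h\mapsto g\circ h\circ\phi^{-1}$ takes the line $p(x)\subset V$ to the line $p'(x)\subset V'$. As $p$ and $p'$ are dominant, it takes $V$ onto $V'$. This gives a projective isomorphism $\psi:P\to P'$ with $p'=\psi\circ p$.

\smallskip
\emph{Step 3: $\psi$ preserves the dual varieties.}
The monodromy representations of $\Vv$ and $\psi^*\Vv'$ on $U\cap\psi^{-1}(U')$ become isomorphic on a normal subgroup of finite index. They are absolutely irreducible on that subgroup, so by Schur's lemma they differ by a character. If $\Delta\neq\psi^{-1}(\Delta')$, a small loop around $\Delta$ would act trivially on $\psi^*\Vv'$, and hence as a scalar on $\Vv$. This contradicts Lemma \ref{lem:mon}. So $\psi(\Delta)=\Delta'$. By biduality, the transformation of $\Pp^N$ that induces $\psi$ takes $X$ to $X'$.
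\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
The image of $T^\perp$ is the largest sub-Hodge structure of $W_nH^n(X\setminus Y_y)$ with no $(n-c,c)$ part. So an isomorphism $H^n(X\setminus Y_y)\cong H^n(X'\setminus Y'_{y'})$ induces an isomorphism of MHS $\phi:\Hh_y\to\Hh'_{y'}$.

By \cite{BPS10}, each component of the locus of Hodge classes in an admissible variation of MHS is algebraic and finite over the base. Apply this to $\Hom(\Hh,\Hh')$ on $U\times U'$. After clearing denominators, the triples $(y,y',\phi)$ form countably many irreducible varieties, finite over $U\times U'$, along which $\phi$ is flat.

For $y$ very general, every such triple lies on a component that dominates $U$. The smooth locus of this component is a correspondence as in Proposition \ref{prop:linear}. So $y'=\psi(y)$ on the smooth locus, and hence on the whole component. The transformation inducing $\psi$ takes $(X,Y_y)$ to $(X',Y'_{y'})$.\qed

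\section{Generic Torelli theorem for hyperplane sections}\label{sec:pure}

\subsection{Cohomology after base change}
The next proposition needs no hypothesis on $X$ or on the embedding.

\begin{prop}\label{prop:nori}
Let $X\subset\Pp^N$ be smooth of dimension $n$, and let $\Pi\subset P$ be a general plane. Let $S$ be any smooth projective surface with a surjective morphism to $\Pi$, and let $S^\circ\subset S$ be a nonempty Zariski open subset mapping to $U$. If $k\geq 0$ and $n-2k\geq3$, then the Hodge structure
\[ W_nH^1(S^\circ,\Vv)\,/\,\nu(H^n_{\prim}(X)) \]
has no component of type $(k,n-k)$.
\end{prop}
\begin{proof}
Write $\Yy=\Yy_S$ and $\Yy^\circ=\Yy_{S^\circ}$. Then $\Yy$ is an integral hypersurface of dimension $n+1$ in the smooth variety $X\times S$.

\smallskip
\emph{Step 1: the singularities of $\Yy$.}
The scheme of pairs $(x,y)$ with $Y_y$ singular at $x$ is a projective bundle over $X$, smooth of dimension $N-1$. By Bertini, its restriction to $\Pi$ is a smooth curve or is empty. The tangent space at $x$ to the fiber of this scheme over $y$ is the kernel of the Hessian of $s_y$. So for $y\in\Pi$ every singular point of $Y_y$ has corank at most one.

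By the Morse lemma with parameters, at each of its singular points $\Yy$ has an equation
\[ x_1^2+\cdots+x_{n-1}^2+f(x_n,z_1,z_2)=0, \]
where $z_1,z_2$ are coordinates on $S$. Here $f\neq0$, as the general fiber is smooth. Minimal exponents are positive, and they add in such a sum \cite{Sa94}. So the minimal exponent of $\Yy$ is greater than $(n-1)/2\geq k+1$.

A hypersurface with minimal exponent greater than $k+1$ has $k$-rational singularities; see Saito's appendix to \cite{FL24}, or \cite{MP22}. By definition, this implies that the natural composite
\[ \Omega^k_{\Yy}\to\underline\Omega^k_{\Yy}\to R\mathcal{H}om(\underline\Omega_{\Yy}^{\,n+1-k},\omega_{\Yy}) \]
is a quasi-isomorphism, where $\underline\Omega^\bullet_{\Yy}$ denotes the graded pieces of the Du Bois complex. Taking hypercohomology in degree $n-k$, we find that cap product with the fundamental class
\[ H^n(\Yy)\to H_{n+2}(\Yy)(-n-1) \]
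is surjective on $\Gr_F^k$.

Let $I\subset W_nH^n(\Yy^\circ)$ be the image of $H^n(\Yy)$. The group $W_nH^n(\Yy^\circ)$ is the image of the cohomology of a resolution of $\Yy$. It therefore lies in the image of $H_{n+2}(\Yy)(-n-1)\to H^n(\Yy^\circ)$. We conclude that
\begin{equation}\label{eq:gr}
\Gr_F^k\big(W_nH^n(\Yy^\circ)/I\big)=0 .
\end{equation}

\emph{Step 2: weak Lefschetz.}
The map $X\times S\to X\times\Pi$ is semismall, since it has one-dimensional fibers only in codimension two. So the direct image of $\Q[n+2]$ is perverse. The complement of the ample divisor $\Yy_\Pi$ is affine, and Artin vanishing gives
\[ H^{n+1}(X\times S,\Yy)=H_c^{n+1}((X\times S)\setminus\Yy)=0 . \]
Hence $I$ is the image of $H^n(X\times S)$.

\smallskip
\emph{Step 3: the Leray filtration.}
Let $L^1\subset H^n(\Yy^\circ)$ be the subspace of classes vanishing on the fibers. The Leray spectral sequence of $\Yy^\circ\to S^\circ$ degenerates, so there is a surjection of MHS $L^1\to H^1(S^\circ,\Vv)$. It remains surjective on $W_n$. By (\ref{eq:gr}), the quotient of $W_nH^1(S^\circ,\Vv)$ by the image of $I\cap L^1$ has no component of type $(k,n-k)$.

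Finally, decompose by K\"unneth a class on $X\times S$ that vanishes on the fibers of $\Yy^\circ$. Its component in $H^n(X)$ is primitive, and contributes an element of $\nu(H^n_{\prim}(X))$. The component in $H^{n-1}(X)\otimes H^1(S)$ maps to zero in $H^1(S^\circ,\Vv)$, because $H^{n-1}(X)$ maps to zero in $\Vv$. The remaining components lie in the next step of the Leray filtration. So the image of $I\cap L^1$ is $\nu(H^n_{\prim}(X))$.
\end{proof}

\subsection{Recovering the extension}
\begin{prop}\label{prop:lift}
Let $X,X'\subset\Pp^N$ satisfy $(*)$ and have the same level $n-2c\geq3$. Let $C^\circ$ be a correspondence with an isomorphism $\phi_1:\Vv'\to\Vv$ of variations of Hodge structure. Then $\Hh\cong\Hh'$ as variations of MHS on $C^\circ$.
\end{prop}
\begin{proof}
Take the preimage in $C^\circ$ of a general plane $\Pi\subset P$. If its dimension exceeds two, cut it by general very ample divisors. This gives a smooth irreducible surface $S^\circ$ dominating $\Pi$, with $\pi_1(S^\circ)\to\pi_1(C^\circ)$ surjective \cite[Theorem 1.1]{FL81}. In particular $H^1(C^\circ,\Vv)\to H^1(S^\circ,\Vv)$ is injective. Let $S$ be a smooth compactification of $S^\circ$ that maps to $\Pi$.

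Consider the morphism of Hodge structures
\[ T'\xrightarrow{\ \phi_1\nu'\ }W_nH^1(S^\circ,\Vv)/\nu(H^n_{\prim}(X)). \]
By Proposition \ref{prop:nori} with $k=c$, and by conjugation, it kills $H^{n-c,c}(X')$. So it is zero, by the definition of $T'$. By semisimplicity, there is a morphism of Hodge structures $\phi_0:T'\to H^n_{\prim}(X)$ with $\phi_1\nu'=\nu\phi_0$. This equality holds on $S^\circ$, hence on $C^\circ$. The image of $\phi_0$ lies in $T$, since each irreducible factor of $T'$ has a nonzero $(n-c,c)$ part.

By Lemma \ref{lem:finite}, $\phi_0$ is injective and $p'$ is dominant. We may then exchange $X$ and $X'$, which gives $\dim T\leq\dim T'$. So $\phi_0$ is an isomorphism. The equality of extension classes now provides an isomorphism of local systems $\Phi:\Gg'\to\Gg$ inducing $\phi_1$ and $\phi_0$.

It remains to see that $\Phi$ respects the Hodge filtrations. By the theorem of the fixed part \cite{SZ85,Sa90}, the flat sections of $\Hom(\Gg',\Gg)$ on $C^\circ$ form a sub-MHS $\Sigma$ of each fiber. There are no nonzero flat maps $\Vv'\to T$ or $T'\to\Vv$, by irreducibility. So $\Sigma$ preserves the weight filtrations and injects into
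\[ \Hom(\Vv',\Vv)\oplus\Hom(T',T). \]
The image $(\phi_1,\phi_0)$ of $\Phi$ is a Hodge class. By strictness, $\Phi$ is a Hodge class. Its dual is the required isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii) and Corollary \ref{cor:degree}}
By \cite{CDK95}, after clearing denominators, the triples $(y,y',\phi_1)$ with $\phi_1:\Vv'_{y'}\to\Vv_y$ an isomorphism of Hodge structures form countably many irreducible varieties, finite over $U\times U'$. If $y$ is very general, any such triple lies on a component dominating $U$. Propositions \ref{prop:lift} and \ref{prop:linear} apply to the smooth locus of that component. As in the proof of (i), we get $y'=\psi(y)$, where $\psi$ comes from a projective transformation taking $X$ to $X'$. This proves (ii), and with it Theorem \ref{thm:pg}.

For the corollary, take $X'=X$ and allow only isometries of the integral lattices. These are Hodge classes of fixed norm, so by \cite{CDK95} they form finitely many components. Hence there is a nonempty Zariski open set of points $y\in U$ whose fiber under the period map is exactly the orbit of $y$ under the projective automorphisms of $X$.\qed

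\section{Calabi--Yau and Fano pairs}\label{sec:ex}

\subsection{Varying the ambient variety}
\begin{prop}\label{prop:vary}
Let $X\subset\Pp^N$ satisfy $(*)$ and have level at least $2$, and let $Y$ be a very general hyperplane section. Then the conclusion of Theorem \ref{thm:main}(i) holds simultaneously for all $X'$ as in that theorem which are linearly normal, have $H^1(\Oo_{X'})=0$, and satisfy infinitesimal Torelli for $H^n_{\prim}(X')$.
\end{prop}
\begin{proof}
An isomorphism of the MHS of the pairs gives, on $W_n$, an isomorphism $H^n_{\prim}(X)\cong H^n_{\prim}(X')$. By \cite{CDK95}, the varieties $X'$ with this property lie on countably many subvarieties of the Hilbert scheme along which the period map is locally constant. By infinitesimal Torelli, the Kodaira--Spencer map vanishes along these subvarieties at our points. So the $X'$ fall into countably many isomorphism classes. Each has a countable Picard group, so there are only countably many $X'$ up to projective equivalence. Apply Theorem \ref{thm:main}(i) to each of them.
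\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CY}(a)]
Embed $X$ and $X'$ by the complete linear systems. The dimension of $F^nH^n(X\setminus Y)=H^0(K_X(Y))$ is $N+1$, so the MHS determines $N$. Infinitesimal Torelli holds because contraction with the volume form is an isomorphism $H^1(T_{X'})\cong H^{n-1,1}(X')$. Now use Proposition \ref{prop:vary}.
\end{proof}

\subsection{Fano hypersurfaces}
Let $X\subset\Pp^{n+1}$ be a smooth hypersurface of degree $d$, with $3\leq d\leq n+1$, and let $R$ be its Jacobian ring. Put $c=\lceil(n+2)/d\rceil-1$ and $k=(c+1)d-n-2$, so that $0\leq k\leq d-1$. Assume $n-2c\geq2$. By Griffiths' description of the Hodge filtration, $X$ has level $n-2c$ and $H^{n-c,c}(X)=R_k$. For very general $X$, the Hodge structure $H^n_{\prim}(X)$ is irreducible, since the monodromy is Zariski dense in the symplectic or orthogonal group.

\begin{lem}\label{lem:hyp}
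If $H^n_{\prim}(X)$ is irreducible and $1\leq r\leq d-2$, then the embedding of $X$ by $\Oo_X(r)$ satisfies $(*)$.
\end{lem}
\begin{proof}
The conormal sequences give a chain of connecting maps
\[ H^0(\Omega_X^n(r+cd))\to H^1(\Omega_X^{n-1}(r+(c-1)d))\to\cdots\to H^c(\Omega_X^{n-c}(r)). \]
The kernel of the first is given by the Jacobian ideal. The others are injective, since Bott vanishing gives $H^j(\Omega^{n-j}_{\Pp^{n+1}}|_X(m))=0$ for $1\leq j<c$ and all $m$. So $R_{k+r}$ injects into $H^c(\Omega_X^{n-c}(r))$, compatibly with multiplication.

A nonzero form $s$ of degree $r\leq d-2$ is nonzero in $R$. Since $k+r\leq2d-3\leq(n+2)(d-2)$, Macaulay's theorem gives $s\cdot R_k\neq0$. As $T=H^n_{\prim}(X)$ is irreducible, this is $(*)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CY}(b)]
Here $c=1$, the level is $n-2\geq2$, and $r=n+2-d\leq d-2$. If another pair $(X',Y')$ of the class has the same MHS, then $H^n_{\prim}(X')\cong H^n_{\prim}(X)$ is irreducible. So both varieties satisfy $(*)$ by Lemma \ref{lem:hyp}. Infinitesimal Torelli holds for these hypersurfaces \cite[Ch.~6]{Vo03}, and Proposition \ref{prop:vary} applies.
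\end{proof}

For $n\geq5$, Corollary \ref{cor:degree} applies as well. Thus, for such a very general $X$, the period map of its Calabi--Yau anticanonical divisors has degree one modulo automorphisms of $X$.

\subsection{Role of the hypotheses}
Some condition on $H^n(X)$ is necessary: for $X=\Pp^3$ and $Y$ a smooth cubic surface, the MHS on $H^3(X\setminus Y)$ is constant. The assumption that $X$ and $X'$ lie in the same projective space cannot be dropped either.

\begin{exmp}
Let $n\geq3$, and let $X'\subset\Pp^{N+1}$ be embedded by a sufficiently ample line bundle. Projection from a point $x\in X'$ embeds the blow-up $X$ of $X'$ at $x$ in $\Pp^N$. A general hyperplane section $Y$ of $X$ is the strict transform of a smooth section $Y'$ through $x$. The variety $X\setminus Y$ is the union of $X'\setminus Y'$ and a divisor isomorphic to $\mathbb{A}^{n-1}$. The Gysin sequence then gives $H^n(X\setminus Y)\cong H^n(X'\setminus Y')$.
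\end{exmp}

When $n=2$, a general plane in $P$ usually contains cuspidal curves. The base changes in Proposition \ref{prop:nori} can then have non-rational singularities, and our proof of Theorem \ref{thm:pg} does not apply.

\begin{ques}
Does Theorem \ref{thm:pg} hold for surfaces?
\end{ques}

\end{document}
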